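# Klein–Gordon equations on the line with an internal mode: uniform decay for the defocusing cubic, and sharp rates for all higher powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study small solutions of a one-dimensional Klein–Gordon equation with an internal mode, under the Fermi golden rule. Chen, Diebou, Kairzhan and Pusateri proved decay on the whole line for a non-localized quartic nonlinearity, with a logarithmic loss. We prove that for a non-localized defocusing *cubic* nonlinearity, every small finite-energy solution tends to zero uniformly on the line, and its radiation lies in $L^6_{t,x}$. We also extend the quartic theorem to every power $p>3$ and determine when the logarithm is present: it occurs exactly when an explicit frequency shift vanishes.

## 1. Introduction

Consider real solutions of
$$u_{tt}+Hu=N(u):=\beta(x)u^2+g(u),\qquad H=-\partial_x^2+1+V(x),\qquad (u,u_t)(0)=(u_0,u_1),\tag{1.1}$$
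where $V,\beta$ are real Schwartz functions. We write $\Box=\partial_t^2-\partial_x^2$, $(f,h)=\int fh\,dx$ and $\|f\|_{j,m}=\|f\|_{H^{j,m}}=\|\langle x\rangle^mf\|_{H^j}$. Our assumptions are as follows. The first two are those of [CDKP].

**(A1)** $H$ has exactly one eigenvalue $\lambda^2$, with $\frac12<\lambda<1$ and normalized eigenfunction $\varphi>0$. The threshold $1$ is not a resonance.

Let $P$ be the orthogonal projection onto $\varphi^\perp$, and put
$$\theta=P(\beta\varphi^2),\quad c_3=(\beta,\varphi^3),\quad \Psi=(H-4\lambda^2+i0)^{-1}\theta,\quad \Psi_0=H^{-1}\theta,$$
$$\Gamma=-\frac2\lambda\operatorname{Im}(\theta,\Psi),\qquad \mu=\frac{5c_3^2}{3\lambda^3}+\frac2\lambda(\theta,\Psi_0)+\frac1\lambda\operatorname{Re}(\theta,\Psi).$$

**(A2)** (Fermi golden rule) $\Gamma>0$.

**(A3)** $g(u)=-bu^3+g_1(u)$, where $g_1\in C^2$ and, for some $p\in(3,4]$, $|g_1^{(j)}(u)|\lesssim|u|^{p-j}$ for $j\le2$ and $|u|\le1$.

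Powers above $4$ satisfy (A3) with $p=4$. By energy conservation, data of small size $\varepsilon$ in $H^1\times L^2$ give global solutions of size $O(\varepsilon)$. We decompose
$$u=a(t)\varphi+v,\qquad v=Pu,\qquad z=\tfrac12(a-i\dot a/\lambda),$$
so that $a=z+\bar z$. Implicit constants never depend on $\varepsilon$ or $t$.

### Previous results

The best all-time result on the whole line is due to Chen, Diebou, Kairzhan and Pusateri [CDKP]. It improves on Kopylova and Komech [KK2], who needed much higher powers. In [CDKP], $g=u^4$, the data are small in $H^{100001}$ and in a weighted $H^3$ space, and $|z(0)|\approx\varepsilon$. The conclusions include asymptotics for $z$, scattering, and
$$\|v(t)\|_\infty\lesssim t^{-1/2}\log(2+\varepsilon^2t),\qquad t\ge\varepsilon^{-2}.$$
The authors describe the quartic power as essentially sharp for their analysis. They leave open both the cubic case and the sharp rate.

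For cubic or quadratic non-localized terms, virial methods give decay *locally in space* [KMM, KM, CMS, CLY]. On the whole line, Delort and Masmoudi [DM] treat odd perturbations of the $\phi^4$ kink up to times $\varepsilon^{-4+}$. Cubic equations with an internal mode have been treated in dimensions three [SW] and two [R], where the cubic term is short range.

Ifrim and Tataru [IT1, IT2] proved global $L^6_{t,x}$ bounds for defocusing cubic flows that are translation invariant and have phase rotation symmetry. Equation (1.1) has neither property.

### New results

**Theorem A (defocusing cubic).** *Assume (A1)–(A3) with any $b>0$. If $\|(u_0,u_1)\|_{H^1\times L^2}\le\varepsilon$ and $\varepsilon$ is small, then*
$$\int_0^\infty\Big(|z|^4+\|v\|_{1,-4}^2+\|v_t\|_{0,-4}^2+\|v\|_{L^6(\mathbb R)}^6\Big)dt\lesssim\varepsilon^2,\qquad \lim_{t\to\infty}\|u(t)\|_{L^\infty(\mathbb R)}=0 .$$

This covers $g=-bu^3+u^4$. It needs no weights on the data, no parity, no repulsivity condition on $V$, and no lower bound on $|z(0)|$. The sign condition cannot be dropped.

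**Proposition B.** *Assume (A1), let $V,\beta$ decay exponentially, and let $g(u)=u-\sin u$, so that $b=-1/6$. There are solutions of arbitrarily small energy norm with $\limsup_{t\to\infty}\|u(t)\|_\infty>0$.*

**Theorem C (all powers above three).** *Assume (A1)–(A3) with $b=0$. Let $\|u_0\|_{2,1}+\|u_1\|_{1,1}\le\varepsilon$, with $\varepsilon$ small. Put $\delta=(p-3)/24$ and $\rho(t)=\varepsilon^2/(1+\varepsilon^2t)$.*

*(a) For $t\ge0$ we have $|z|^2\lesssim\rho$ and $\|v\|_\infty\lesssim\langle t\rangle^{-1/2}\log(2+\varepsilon^2t)$. There is a solution $v_+=Pv_+$ of $(\partial_t^2+H)v_+=0$ with*
$$\|(v-v_+,\partial_t(v-v_+))(t)\|_{H^2\times H^1}\lesssim\varepsilon(1+\varepsilon^2t)^{-\delta}.$$

*Suppose in addition that $|z(0)|\ge c_0\varepsilon$, where $c_0>0$ is fixed and $\varepsilon$ is small depending on $c_0$. Then:*

*(b) For some $\psi_\infty\in\mathbb R$,*
$$z(t)=e^{i\lambda t+i\psi_\infty}\big(|z(0)|^{-2}+\Gamma t\big)^{-\frac12-i\mu/\Gamma}\big(1+O(\rho^\delta)\big).$$

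*(c) For all $t\ge0$,*
$$\|v(t)\|_\infty\lesssim\langle t\rangle^{-1/2}\quad\text{if }\mu\ne0,\qquad\qquad 1+\sqrt t\,\|v(t)\|_\infty\approx\log(2+\varepsilon^4t)\quad\text{if }\mu=0 .$$

The equation and data of [CDKP] satisfy all the hypotheses of Theorem C. Their logarithm can therefore be removed if and only if $\mu\neq0$. When $\mu=0$, it first appears at time $\varepsilon^{-4}$, not $\varepsilon^{-2}$.

Both cases occur for every $V$ satisfying (A1). Indeed, $f=\beta\varphi^2$ can be any real $C_c^\infty$ function, and $\mu$ is a continuous quadratic form in $f\in H^{0,4}$. It is positive on nonzero Schwartz functions with spectral support in $(4\lambda^2,\infty)$. It is negative on those with spectral support in $(\max(1,8\lambda^2/3),4\lambda^2)$. The set $\{\Gamma=0\}$ is a subspace of codimension two, so its complement is dense and connected. Hence $\mu$ vanishes somewhere on that complement.

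Theorem A gives no pointwise rate. By time reversibility, no rate can hold uniformly on a ball of the energy space. We do not obtain modified scattering in the cubic case, and we do not treat the $\phi^4$ kink.

### Methods

Theorem A uses an interaction Morawetz functional, following [CGT, PV, IT1]. Its derivative is the integral of the determinant of the stress–energy tensor (compare [Se]). For a real Klein–Gordon field this determinant has no sign. The main new step, in Section 2, shows that its space-time integral is nevertheless coercive. The local estimate combines a virial identity from [KMM, KM] with smoothing, a strategy due to Cuccagna and Maeda [CM]. The quadratic normal form for $z$ is the one in [CDKP].

For Theorem C we switch off the localized forcing at dyadic times and compare the resulting nonlinear solutions. This amounts to commuting with half of a Lorentz boost, and it is what reaches all $p>3$.

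## 2. An $L^6$ estimate for the real defocusing equation

**Proposition 2.1.** *Assume (A3) with $b>0$. Let $w\in H^2(\mathbb R^2)$ be real and vanish for large $|t|$. Suppose $\sup_t\|(w,w_t)\|_{H^1\times L^2}\le\varepsilon$ with $\varepsilon$ small, and put $F=(\Box+1)w-g(w)$. Then*
$$\iint w^6\lesssim\iint F^2+\varepsilon^2\iint|F|(|w_t|+|w_x|).$$

**Proof.** By density we may take $w\in C_c^\infty$. In this proof $\|\cdot\|$ is the $L^2(\mathbb R^2)$ norm, and hats denote the unitary space-time Fourier transform. Put
$$X=\|w^3\|,\qquad Q=w_t^2-w_x^2,\qquad h=(\Box+1)w=-bw^3+f .$$
Then $\|f\|\le\|F\|+C\varepsilon^{p-3}X$.

*Step 1: the interaction identity.* Let $W=\frac12w^2-\int_0^wg$, and set
$$E=\tfrac12(w_t^2+w_x^2)+W,\qquad J=-w_tw_x,\qquad S=E-2W.$$
Then $E_t+J_x=Fw_t$ and $J_t+S_x=-Fw_x$. Therefore
$$\frac d{dt}\int J(t,x)\int_{-\infty}^xE(t,y)\,dy\,dx=\int(ES-J^2)\,dx+O\Big(\varepsilon^2\int|F|(|w_t|+|w_x|)\Big).$$
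We have $4(ES-J^2)=Q^2-4W^2$ and $4W^2=w^4+bw^6+O(|w|^{p+3})$. Integration in time gives
$$\mathcal D:=\iint(Q^2-w^4-bw^6)\le C\varepsilon^2\iint|F|(|w_t|+|w_x|)+C\varepsilon^{p-3}X^2.\tag{2.1}$$
It remains to bound $\mathcal D$ from below.

*Step 2: two identities.* Let $m=\tau^2-\xi^2$ be the symbol of $-\Box$. Put $\ell=-m$ for $m<2$ and $\ell=m-4$ for $m\ge2$, so that $m(m-4)=\ell^2+4\ell$. Split $q=w^2=q_-+q_+$ according to $m<2$ or $m\ge2$, and define
$$Y=\|\ell\hat q\|,\qquad I_\pm=\int\ell\,|\hat q_\pm|^2,\qquad\Lambda=X+Y+\|f\|.$$
Note that $\|h\|\lesssim\Lambda$. We write $\mathcal R$ for any term that is $O((\|f\|+\varepsilon\Lambda)\Lambda)$.

Since $(1+\frac12\Box)q=Q+wh$,
$$\|Q\|^2-\|q\|^2=\tfrac14\int m(m-4)|\hat q|^2-2\iint Qwh-\|wh\|^2 .$$
Integration by parts gives $\iint Qw^4=-\frac15\iint w^5\Box w=\frac15X^2+\mathcal R$. Hence
$$\mathcal D=\tfrac14Y^2+I_-+I_+-\tfrac35bX^2-2\iint Qwf+\mathcal R.\tag{2.2}$$
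Similarly,
$$\int m|\hat q|^2=4\iint w^2Q=-\tfrac43\iint w^3\Box w=\tfrac43\|q\|^2+\tfrac43bX^2+\mathcal R.$$
The left side equals $I_+-I_-+4\|q_+\|^2$. Thus
$$I_+-I_-=\tfrac43\big(\|q_-\|^2-2\|q_+\|^2\big)+\tfrac43bX^2+\mathcal R.\tag{2.3}$$

*Step 3: projection to the mass shell.* Fix a smooth $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. For $0<\kappa\le\frac1{100}$ let
$$\hat U_\kappa=1_{\tau>0}\,\chi\big((m-1)/\kappa\big)\hat w,\qquad d_\kappa=w-U_\kappa-\bar U_\kappa .$$
For fixed $\xi$, the multiplier is a bump in $\tau$ of width $s=\kappa/\langle\xi\rangle$. Its time kernel is $O(s(1+s|t|)^{-2})$. On each region $\langle\xi\rangle\sim2^n$, these kernels have a common majorant with integral $O(1)$. On the same region, the spatial Fourier transform of $w(t)$ has $L^1$ norm $O(2^{-n/2}\varepsilon)$. Summing in $n$,
$$\|U_\kappa\|_\infty+\|d_\kappa\|_\infty\lesssim\varepsilon\quad\text{uniformly in }\kappa.$$
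Moreover, $\hat d_\kappa$ is supported in $|m-1|\ge\kappa/2$, and $|\hat d_\kappa|\le|\hat h|/|m-1|$.

For future timelike vectors we have the reverse triangle inequality
$$\sqrt{m(k+k')}\ge\sqrt{m(k)}+\sqrt{m(k')}.$$
It has two consequences:

- $U_\kappa^n$ has Fourier support in $\{\tau>0,\ m\ge0.99n^2\}$.
- $|U_\kappa|^2$ has Fourier support in $\{m\le4\kappa^2\}$.

Write $U,d$ for the choice $\kappa=\frac1{100}$. Then $\|d\|\lesssim\Lambda$, and
$$q=2|U|^2+U^2+\bar U^2+e,\qquad e=2(U+\bar U)d+d^2,\qquad\|e\|\lesssim\varepsilon\Lambda.$$
Splitting $e=e_-+e_+$ as we did $q$, we obtain
$$q_-=2|U|^2+e_-,\qquad q_+=U^2+\bar U^2+e_+.\tag{2.4}$$

*Step 4: four estimates.*

(i) *$I_-\ge-C\varepsilon^2\Lambda^2$.* Only the region $0<m<2$ contributes negatively. For dyadic $\nu\le2$, consider the shell $\{\nu^2/4<m\le\nu^2,\ m<2\}$ and take $\kappa=\nu/200$. The Fourier transform of $(U_\kappa+\bar U_\kappa)^2$ vanishes on this shell. So $\hat q$ has norm $O(\varepsilon\|d_\kappa\|)$ there. Finally,
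$$\sum_\nu\nu^2\|d_{\nu/200}\|^2\lesssim\|(m-1)\hat w\|^2=\|h\|^2.$$

(ii) *$\sqrt{20}\,\|U^3\|\le X+C\varepsilon\Lambda$.* We have $\|(U+\bar U)^3\|\le X+C\varepsilon^2\Lambda$. By the support properties, $\iint U^6=\iint U^4|U|^2=0$. Therefore
$$\|(U+\bar U)^3\|^2=20\|U^3\|^2+30\operatorname{Re}\iint U^4\bar U^2 .$$
On the Fourier support of $U^4$ we have $\ell\ge1$ and $\widehat{U^2}=\hat q-\hat e$. So the last integral is $O(\varepsilon\|U^3\|\Lambda)$, and (ii) follows.

(iii) *$\big|\|q_-\|^2-2\|q_+\|^2\big|\le\frac13bX^2+\mathcal R$.* Insert (2.4). The quartic terms cancel, because $\||U|^2\|=\|U^2\|$. What remains is
$$4\iint(|U|^2-U^2-\bar U^2)e+\mathcal R=-8\iint(U^3+\bar U^3)d+\mathcal R .$$
On the Fourier support of $U^3+\bar U^3$ we have $m-1\ge7.9$. By (ii), the main term is at most
$$\frac{8\sqrt2}{7.9}\|U^3\|\,\|h\|\le\frac{8}{7.9\sqrt{10}}\,bX^2+\mathcal R$$
in absolute value. The constant is less than $\frac13$.

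(iv) *$\|Qw\|\lesssim\Lambda$.* The symbol $1-m/2$ equals $1+\ell/2$ for $m<2$ and $-1-\ell/2$ for $m\ge2$. Hence $Q=2|U|^2-U^2-\bar U^2+O_{L^2}(\Lambda)$. Now use Hölder's inequality and (ii).

*Conclusion.* By (2.3) and (iii), $I_+-I_-\ge\frac89bX^2+\mathcal R$. With (2.2), (i) and (iv), this gives
$$\mathcal D\ge\tfrac14Y^2+\big(\tfrac89-\tfrac35\big)bX^2-C(\|f\|+\varepsilon\Lambda)\Lambda .$$
For small $\varepsilon$ we get $\frac14bX^2\le\mathcal D+C\|f\|^2$. Insert (2.1) and the bound on $\|f\|$, and absorb the small multiples of $X^2$. ∎

## 3. The internal mode and the local radiation

We use the following theorem of Komech and Kopylova [KK1], which holds with any weight larger than $5/2$. Under (A1), solutions of $(\partial_t^2+H)U=0$ satisfy, for $j=0$,
$$\|PU(t)\|_{j+1,-4}+\|PU_t(t)\|_{j,-4}\lesssim\langle t\rangle^{-3/2}\big(\|U(0)\|_{j+1,4}+\|U_t(0)\|_{j,4}\big).\tag{3.1}$$
Applying this to $U_t$ gives the case $j=1$.

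For the flat flow, the change of variables $k\mapsto\langle k\rangle$ and Plancherel's theorem give
$$\sup_x\|M(D)e^{it\langle D\rangle}f\|_{L^2_t}\lesssim\sup_k\Big(|M(k)|\sqrt{\langle k\rangle/|k|}\Big)\|f\|_2 .\tag{3.2}$$
By Minkowski's inequality, (3.2) extends to Duhamel integrals with sources in $L^1_tL^2_x$.

Put $k_*=\sqrt{4\lambda^2-1}$. By the Jost formula for the resolvent, $\Psi$ is bounded with all its derivatives. Moreover $\Psi=c_\pm e^{-ik_*|x|}$ as $x\to\pm\infty$, up to rapidly decreasing terms. The function $\Psi_0$ is Schwartz. Define
$$v_*=z^2\Psi+\bar z^2\bar\Psi+2|z|^2\Psi_0,\qquad r=v-v_*,\qquad r_j(t)=\|r(t)\|_{j,-4}.$$
The energy bound gives $|z|+\|v\|_\infty+r_1\lesssim\varepsilon$. Use $v^2=v_*^2+r(v+v_*)$, assumption (A3), and the decay of $\beta$ and $\varphi$. This yields
$$\|PN(u)-a^2\theta-g(v)\|_{j,4}\lesssim|z|^3+\varepsilon r_j,\qquad j=0,1.\tag{3.3}$$
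Fix a smooth even $\sigma$, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. The right side of (3.3) also bounds $g(v)$ and $g(\sigma v)$ in $H^j(-2,2)$.

**Lemma 3.1.** *There is a polynomial $B=z+O(|z|^2)$ in $z,\bar z$ such that*
$$\dot B=i\lambda B-\big(\tfrac\Gamma2+i\mu_b\big)|B|^2B+O\big(|B|r_0+r_0^2+|B|^p\big),\qquad\mu_b=\mu-\tfrac{3b}{2\lambda}\|\varphi\|_4^4 .$$

**Proof.** We have $\dot z=i\lambda z+\frac1{2i\lambda}(N(u),\varphi)$, and
$$(N(u),\varphi)=c_3a^2+2a(\theta,v_*)-b\|\varphi\|_4^4a^3+O(|z|r_0+r_0^2+|z|^p).$$
Adding $\frac{c_3}{2\lambda^2}(z^2-2|z|^2-\frac13\bar z^2)$ to $z$ removes the quadratic terms. It contributes $-\frac{5ic_3^2}{3\lambda^3}$ to the coefficient of $|z|^2z$. The two cubic terms above contribute
$$\frac1{2i\lambda}\big[2(\theta,\Psi)+4(\theta,\Psi_0)-3b\|\varphi\|_4^4\big].$$
The other cubic monomials are nonresonant, and a cubic correction removes them. ∎

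Let $h_1=e^{-2i\lambda t}z^2$ and $h_2=|z|^2$ for $t\ge0$, and extend both by zero to $t<0$. For $t>0$ we have $|\dot h_i|\lesssim|z|(|z|^2+r_0^2)$. Define
$$\omega(t)=\sum_{i=1,2}\int_0^\infty\langle s\rangle^{-3/2}|h_i(t)-h_i(t-s)|\,ds .$$

By a *Dirichlet solution* of $(\Box+1)y=G_0$ we mean a solution on each half-line $\pm x>0$ with $y(t,0)=0$. Each half extends to an odd solution on the line. Norms of $y$ are taken on the two half-lines.

**Lemma 3.2.** *Let $j\in\{0,1\}$. Let $(\partial_t^2+H)\tilde v=a^2\theta+G$, with data of size $O(\varepsilon)$ in $H^{j+1}\times H^j$. Let $y$ be the Dirichlet solution with source $G_0$ and data $\sigma(\tilde v,\tilde v_t)(0)$. Then*
$$\|P(\tilde v-\sigma y)-v_*\|_{j+1,-4}\lesssim\varepsilon\langle t\rangle^{-3/2}+\omega(t)+\int_0^t\langle t-s\rangle^{-3/2}\big(\|y\|_{j+1,-4}+\|G-\sigma G_0\|_{j,4}\big)ds .$$

**Proof.** The function $\tilde v-\sigma y$ has data supported in $[-2,2]$, and
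$$(\partial_t^2+H)(\tilde v-\sigma y)=a^2\theta+G-\sigma G_0+2\sigma'y_x+(\sigma''-V\sigma)y .$$
Apply (3.1) to the data and to every source except $a^2\theta$.

The response to $a^2\theta$ is $\int_0^ta^2(t-s)K(s)\,ds$, where $K(s)=H^{-1/2}\sin(s\sqrt H)\theta$. We have $\int_0^\infty e^{-2i\lambda s}K\,ds=\Psi$ and $\int_0^\infty K\,ds=\Psi_0$. By (3.1), this response differs from $v_*$ by $O(\omega)$ in $H^{2,-4}$. ∎

## 4. Proofs of Theorem A and Proposition B

By continuity of the flow on bounded time intervals, it suffices to prove the integral bound for data in $H^2\times H^1$, with constants depending only on the energy norm. Let $R\ge2$ be a large constant to be chosen, and assume $\varepsilon\le1/R$. Until $R$ is fixed, constants do not depend on it.

Put $\zeta=R/(R+\langle x\rangle)$. For finite $T$ define
$$\mathcal L=\||z|^2+r_0\|_{L^2(0,T)},\qquad\mathcal V^2=\int_0^T\!\!\int\zeta^2\big(v_x^2+\langle x\rangle^{-2}v^2\big).$$
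By (3.3),
$$(\Box+1)v=g(v)+F_v,\qquad\|F_v\|_{0,4}\lesssim|z|^2+r_0 .\tag{4.1}$$

*Step 1: virial estimate.* Let $\psi=\int_0^x\zeta^2$, so that $|\psi|\le\min(|x|,R)$. Let $I=\int(\psi v_x+\frac12\psi'v)v_t=O(R\varepsilon^2)$. Integration by parts gives
$$-\dot I=\int((\zeta v)_x)^2+\frac12\int(\log\zeta)''\zeta^2v^2+\int\zeta^2\Big(\int_0^vg-\frac12vg(v)\Big)-\int\Big(\psi v_x+\frac12\psi'v\Big)F_v .$$
The third term is nonnegative, since its bracket is $\frac b4v^4+O(|v|^{p+1})$. For the other terms we use
$$(\log\zeta)''\ge-R^{-1}\langle x\rangle^{-3},\qquad|\zeta'|\le\zeta/\langle x\rangle,\qquad\zeta\ge1/(2\langle x\rangle),$$
and Hardy's inequality $\int\langle x\rangle^{-2}f^2\lesssim\int f_x^2+\int_{-1}^1f^2$ with $f=\zeta v$. We obtain $\mathcal V^2\lesssim R\varepsilon^2+R^{-1}\mathcal V^2+\mathcal L\mathcal V+\mathcal L^2$. For large $R$,
$$\mathcal V\lesssim R^{1/2}\varepsilon+\mathcal L.\tag{4.2}$$

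*Step 2: smoothing.* Let $\chi_R(x)=1-\sigma(x/R)$. Apply Lemma 3.2 with $j=0$, $\tilde v=\chi_Rv$ and
$$G_0=\chi_Rg(v)-2\chi_R'v_x-\chi_R''v,\qquad G=G_0+\chi_R(PN(u)-g(v))-a^2\theta .$$
By (3.3), $\|G-\sigma G_0\|_{L^2_tH^{0,4}}\lesssim R^{-1}\mathcal L$.

On $[0,T]\times[-2R,2R]$ we have $\|v_x\|_{L^2}+R^{-1}\|v\|_{L^2}\lesssim\mathcal V$. Hence
$$\|G_0\|_{L^1_xL^2_t}\lesssim R^{1/2}(\varepsilon^2R+R^{-1})\mathcal V\lesssim R^{-1/2}\mathcal V .$$
After a Laplace transform in time, the retarded inverse of $\Box+1$ has kernel $e^{-\kappa|x-x'|}/(2\kappa)$ with $\operatorname{Re}\kappa>0$. The $x$-derivative of this kernel is bounded by $\frac12$. Plancherel's theorem, together with (3.2) for the data, gives
$$\|y_x\|_{L^\infty_xL^2_t}\lesssim\varepsilon+R^{-1/2}\mathcal V.$$
Since $y(t,0)=0$, the same bound holds for $\|y\|_{L^2_tH^{1,-4}}$.

Next, $\|v-P\tilde v\|_{L^2_tH^{0,-4}}\lesssim R^{-2}\mathcal V$. Also
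$$\|h_i-h_i(\cdot-s)\|_{L^2(0,T)}\lesssim\min(\mathcal L,\ s\varepsilon\mathcal L+s^{1/2}\varepsilon^2).$$
Splitting the integral defining $\omega$ at $s=1/\varepsilon$ gives $\|\omega\|_{L^2(0,T)}\lesssim\varepsilon+\varepsilon^{1/2}\mathcal L$. Combining these bounds with (4.2),
$$\|r_0\|_{L^2(0,T)}\lesssim\varepsilon+R^{-1/2}\mathcal L.\tag{4.3}$$

*Step 3: damping.* Lemma 3.1 gives $\frac d{dt}|B|^2\le-\frac\Gamma2|B|^4+Cr_0^2$. Hence $\mathcal L\lesssim\varepsilon+\|r_0\|_{L^2(0,T)}$. Now fix $R$ large. Then (4.3) and (4.2) give $\mathcal L+\mathcal V\lesssim\varepsilon$, uniformly in $T$. Differentiating $\int\langle x\rangle^{-8}vv_t$ and using (4.1) also gives $\|v_t\|_{L^2_tH^{0,-4}}\lesssim\varepsilon$.

*Step 4: the whole line.* Let $\chi(t)$ equal $1$ on $[1,T]$ and be supported in $[0,T+1]$, with derivatives bounded independently of $T$. Apply Proposition 2.1 to $w=\chi v$. The source is
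$$F=\chi F_v+2\chi'v_t+\chi''v+\chi g(v)-g(\chi v).$$
The first term is controlled by (4.1) and Step 3. The sum of the others is $O(\varepsilon)$ in $L^\infty_tL^2_x$ and is supported in two unit time intervals. Thus
$$\iint F^2+\iint|F|(|w_t|+|w_x|)\lesssim\varepsilon^2,$$
and so $\int_0^\infty\|v\|_6^6\,dt\lesssim\varepsilon^2$.

For any small finite-energy solution, $\|v\|_6^6$ and $|z|^4$ are now integrable and Lipschitz in $t$. They therefore tend to zero. Since $\|v\|_\infty^4\le4\|v\|_6^3\|v_x\|_2$, Theorem A follows. ∎

**Proof of Proposition B.** Take the sine-Gordon breather
$$\mathfrak b=4\arctan\frac{\epsilon\sin(\sqrt{1-\epsilon^2}\,t')}{\sqrt{1-\epsilon^2}\,\cosh\epsilon x'},$$
where $(t',x')$ is the Lorentz boost of $(t,x-x_0)$ with speed $\frac12$. Its energy norm is $O(\epsilon^{1/2})$, and $|\mathfrak b|\lesssim\epsilon e^{-\epsilon|x-x_0-t/2|}$. Choose $\epsilon$ small and then $x_0$ large. For $t\ge0$ we then have
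$$\|V\mathfrak b\|_2+\|\beta\mathfrak b\|_{L^2\cap L^\infty}\le\epsilon^5e^{-\epsilon t/2}.$$
Solve
$$(\partial_t^2+H)w=-V\mathfrak b+\beta(\mathfrak b+w)^2+g(\mathfrak b+w)-g(\mathfrak b)$$
by Duhamel's formula from $t=\infty$, in the ball $\sup_{t\ge0}e^{\epsilon t/2}\|(w,w_t)\|_{H^1\times L^2}\le\epsilon^3$. The linear flow is bounded in the energy norm. The right side has Lipschitz constant $O(\epsilon^2)$, and time integration costs $O(1/\epsilon)$. So the map is a contraction of the ball. The solution $u=\mathfrak b+w$ satisfies $\limsup\|u\|_\infty\gtrsim\epsilon$. ∎

## 5. Odd solutions of the flat equation

Let $y$ be a real odd solution of $(\Box+1)y=G$ on $[0,T]$. Let $Z=t\partial_x+x\partial_t$ be the Lorentz boost, which commutes with $\Box$. Define the profile $f=e^{-it\langle D\rangle}(y_t+i\langle D\rangle y)$. Then $f_t=e^{-it\langle D\rangle}G$ and $Zy=\operatorname{Re}e^{it\langle D\rangle}(xf)$. In particular,
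$$\|y\|_{H^2}+\|Zy\|_2+\langle t\rangle^{-1}\|xy\|_2\lesssim\|f(t)\|_{1,1}.\tag{5.1}$$
Put
$$\mathcal E(y)=\|f(0)\|_2+\|G\|_{L^1L^2},$$
$$\mathcal Z(y)=\|f(0)\|_{1,1}+\|G\|_{L^1H^1}+\|ZG\|_{L^1L^2}+\|xG\|_{L^\infty L^2}.$$

**Lemma 5.1.** *The following bounds hold uniformly in $T$.*

*(a) $\|f(t)\|_2\le\mathcal E$, $\ \|f(t)\|_{1,1}\lesssim\mathcal Z$, and $\|y(t)\|_\infty\lesssim\langle t\rangle^{-1/2}\mathcal E^{\frac12-\delta}\mathcal Z^{\frac12+\delta}$.*

*(b) If $f(0)=0$, then*
$$\|f(t)\|_2\lesssim\|G\|_{L^2H^{1,4}},\qquad\|f(t)\|_{1,1}\lesssim\|\langle s\rangle G\|_{L^2_sH^{1,4}},\qquad\|y(t)\|_\infty\lesssim\int_0^t\langle t-s\rangle^{-1/2}\|G(s)\|_{1,4}\,ds.$$

*(c) For $\tau\ge1$, $1\le d\le\sqrt\tau$ and $I=[\tau,2\tau]\cap[0,T]$,*
$$\|y\|_{L^2(I;H^{2,-4})}\lesssim\min\big(\tau^{-3/4}\mathcal Z,\ d^{-1/2}\mathcal E+\tau^{-1}d^{1/2}\mathcal Z\big).$$

**Proof.** Hats now denote the spatial Fourier transform.

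(a) The first bound is immediate. The second follows by integrating the identity
$$\langle k\rangle\partial_k(e^{-it\langle k\rangle}\hat G)=-e^{-it\langle k\rangle}\widehat{ZG}+\partial_t\big(e^{-it\langle k\rangle}\widehat{xG}\big).$$
For the third, let $f_n$, $n\ge0$, be the inhomogeneous Littlewood–Paley pieces of $f$. The standard dispersive estimate is $\|e^{it\langle D\rangle}f_n\|_\infty\lesssim\langle t\rangle^{-1/2}2^{3n/2}\|f_n\|_1$. Combine it with $\|f_n\|_1^2\lesssim\|f_n\|_2\|xf_n\|_2$ and $\|\langle x\rangle f_n\|_2\lesssim2^{-n}\|f\|_{1,1}$, and sum in $n$. This gives
$$\|\langle D\rangle^{-1}e^{it\langle D\rangle}f\|_\infty\lesssim\langle t\rangle^{-1/2}\|f\|_2^{\frac12-\delta}\|f\|_{1,1}^{\frac12+\delta}.\tag{5.2}$$

(b) Taking $M(k)=e^{ikx}-1$ in (3.2) gives
$$\|e^{it\langle D\rangle}f(x)-e^{it\langle D\rangle}f(0)\|_{L^2_t}\lesssim\langle x\rangle^{1/2}\|f\|_2.\tag{5.3}$$
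For odd $f$ the value at $0$ vanishes, and duality gives the first bound.

For the second, apply $\langle k\rangle\partial_k$ to $\int_0^te^{-is\langle k\rangle}\hat G\,ds$. The term $\int sk\,e^{-is\langle k\rangle}\hat G\,ds$ is bounded by the dual of (3.2) with $M=k/\langle k\rangle$. The remaining contributions to the norm are bounded by $\|G\|_{L^1H^{1,1}}$. The third bound follows from (5.2) and Duhamel's formula.

(c) Write $|\cdot|_I$ for the $L^2_t(I)$ norm at fixed $x$. The function $Zy$ solves the equation with source $ZG$, and its initial energy norm is $O(\mathcal Z)$. So (3.2) and (5.3) give
$$|y_t(x)|_I\lesssim\langle x\rangle^{1/2}\mathcal E,\qquad|Zy(x)-Zy(0)|_I\lesssim\langle x\rangle^{1/2}\mathcal Z,\qquad|\partial_xZy(x)|_I+|y_{xt}(x)|_I\lesssim\mathcal Z .$$
Since $ty_{xx}=\partial_xZy-y_t-xy_{xt}$, we get $|y_{xx}(x)|_I\lesssim\tau^{-1}\langle x\rangle\mathcal Z$. As $y(t,0)=0$, it remains to bound $|y_x(0)|_I$.

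First, $ty_x(t,0)=Zy(t,0)$. Use (3.2) for $|k|>\tau^{-1/2}$ and Bernstein's inequality for $|k|\le\tau^{-1/2}$. This gives $|Zy(0)|_I\lesssim\tau^{1/4}\mathcal Z$, and hence the first bound.

Second, $ty_x=Zy-xy_t$ gives, for $0\le x\le d$,
$$|y_x(x)-y_x(0)|_I\lesssim\tau^{-1}(d^{1/2}\mathcal Z+d^{3/2}\mathcal E).$$
The average of $y_x$ over $[0,d]$ is $y(d)/d$, and $|y(d)|_I\lesssim d^{1/2}\mathcal E$ by (5.3). Since $d^2\le\tau$, the second bound follows. ∎

## 6. Proof of Theorem C

Weighted $H^2\times H^1$ regularity persists, by the usual local theory. Put $\eta=\varepsilon^{2\delta}$. We assume on $[0,T]$ that
$$\|\langle t\rangle^{\frac12+\delta}r_2\|_{L^2(0,T)}\le\eta,\tag{6.1}$$
and we improve the right side to $C\eta^2$.

### Step 1: the internal mode

By (6.1) and $r_0\lesssim\varepsilon$,
$$\int_t^Tr_0\lesssim\eta\langle t\rangle^{-\delta},\qquad D(t):=\int_t^Tr_0^2\lesssim\min(\varepsilon,\langle t\rangle^{-1}).$$
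Let $n=|B|\exp(-C\int_0^tr_0)$, so that $n\approx|B|$, and let $\tilde n=n+CD$. For suitable $C$, Lemma 3.1 gives $\frac d{dt}\tilde n\le-\frac\Gamma4n^3$. In particular $\tilde n\lesssim\varepsilon$.

If $\tilde n(t)\le2CD(t/2)$, then $\tilde n(t)\lesssim\langle t\rangle^{-1}$. Otherwise $n\ge\tilde n/2$ on $[t/2,t]$, and integration gives $\tilde n(t)\lesssim t^{-1/2}$. In both cases $|z|^2\lesssim\rho$.

For $s\le t/2$ it follows that
$$|h_i(t)-h_i(t-s)|\lesssim\min(\rho,s\rho^{3/2})+\rho^{1/2}\langle t\rangle^{-1},\qquad\rho=\rho(t).$$
For $s>t/2$ we bound the two terms separately. Therefore
$$\omega(t)\lesssim\rho^{5/4}+\rho^{1/2}\langle t\rangle^{-1}+\langle t\rangle^{-3/2}\log(1+\varepsilon^2t)\lesssim\varepsilon^{1/4}\langle t\rangle^{-9/8}.\tag{6.2}$$

### Step 2: switching off the source

We treat $x>0$; the other half-line is identical. Let $w$ be the odd extension of $\sigma v|_{x>0}$, and put $\tilde g(w)=\operatorname{sgn}(x)\,g(\operatorname{sgn}(x)w)$. Then $(\Box+1)w=\tilde g(w)+F$, where $F$ is the odd extension of
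$$\sigma(PN(u)-Vv)-2\sigma'v_x-\sigma''v-g(\sigma v).$$
By (3.3),
$$F=z^2\Theta+\bar z^2\bar\Theta+2|z|^2\Theta_0+O_{H^{1,4}}(\rho^{3/2}+r_2).\tag{6.3}$$
Here $\Theta$ and $\Theta_0$ are odd Schwartz functions, and $\Theta=(-\partial_x^2-k_*^2)(\sigma\Psi)$ for $x>0$. In particular,
$$\|\langle t\rangle^{\frac12-\delta}F\|_{L^2H^{1,4}}\lesssim\eta.\tag{6.4}$$

Regard $F$ as given. For $R=1,2,4,\dots$, let $w_R$ solve
$$(\Box+1)w_R=\tilde g(w_R)+1_{t\le R}F$$
with the same data as $w$, and let $f_R$ be its profile. Then $w_R=w$ for $t\le R$. So only finitely many $w_R$ are distinct on $[0,T]$.

We make a second continuity argument. Assume on a subinterval $[0,T']$ that $\|w_R(t)\|_\infty\le\eta^{1/2}\langle t\rangle^{-\frac12+2\delta}$ for all $R$. Since $(p-1)(\frac12-2\delta)\ge1+6\delta$, we have
$$|g'|\lesssim\eta\langle t\rangle^{-1-6\delta}\tag{6.5}$$
on the range of values allowed by this assumption.

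Note that $Z\tilde g(w_R)=g'(\pm w_R)Zw_R$. Apply Lemma 5.1(a) to the data and the nonlinearity, and Lemma 5.1(b) to the source $F$. With (5.1), (6.4) and (6.5), we get
$$\sup_t\|f_R\|_{1,1}\lesssim\eta R^{\frac12+\delta}+\eta\sup_t\|f_R\|_{1,1},$$
$$\sup_t\|f_{2R}-f_R\|_2\lesssim\eta R^{-\frac12+\delta}+\eta\sup_t\|f_{2R}-f_R\|_2 .$$
The last term in each line is absorbed.

Let $y_0$ solve the flat linear equation with the data of $w$ and source $\tilde g(w_1)$. For dyadic $R\ge1$, let $y_R$ have zero data and source $\tilde g(w_{2R})-\tilde g(w_R)$. This source vanishes for $t\le R$, so (6.5) gains a factor $\eta R^{-6\delta}$:
$$\mathcal Z(y_0)\lesssim\eta^2,\qquad\mathcal E(y_R)\lesssim\eta^2R^{-\frac12-5\delta},\qquad\mathcal Z(y_R)\lesssim\eta^2R^{\frac12-5\delta}.$$
Lemma 5.1(a) gives $\|y_0\|_\infty\lesssim\eta^2\langle t\rangle^{-1/2}$ and $\|y_R\|_\infty\lesssim\eta^2R^{-4\delta}\langle t\rangle^{-1/2}$.

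Now $w_R$ is the sum of $y_0$, the $y_{R'}$ with $1\le R'<R$, and the linear response to $1_{t\le R}F$. By Lemma 5.1(b), (6.4) and Cauchy–Schwarz, that response is $O(\eta\langle t\rangle^{-\frac12+2\delta})$ in $L^\infty$. This closes the second continuity argument, so all these bounds hold on $[0,T]$.

The sum $y=y_0+\sum_Ry_R$ is the Dirichlet solution with source $g(\sigma v)$ and data $\sigma(v,v_t)(0)$. On $[\tau,2\tau]$ we estimate its terms by Lemma 5.1(c):

- For $y_0$ and for $R\le\sqrt\tau$, use the first bound.
- For $\sqrt\tau<R\le2\tau$, use the second with $d=\max(1,\tau/R)$. It gives $\eta^2\tau^{-1/2}R^{-5\delta}$.
- For $R>2\tau$, $y_R$ vanishes.

The total is $O(\eta^2\tau^{-\frac12-\frac52\delta})$. Using (5.1) for $t\le1$, we conclude that
$$\|\langle t\rangle^{\frac12+\delta}y\|_{L^2H^{2,-4}}+\sup_t\langle t\rangle^{1/2}\|y\|_\infty\lesssim\eta^2.\tag{6.6}$$

### Step 3: closing the bootstrap, and part (a)

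Convolution with $\langle t\rangle^{-3/2}$ maps $\langle t\rangle^{-\frac12-\delta}L^2$ into $\langle t\rangle^{-\frac12-\delta}(L^2\cap L^\infty)$. To see this, use $\langle t\rangle^{\nu}\lesssim\langle s\rangle^\nu+\langle t-s\rangle^\nu$ with $\nu=\frac12+\delta$, and Young's inequality.

Apply Lemma 3.2 with $j=1$, $\tilde v=v$ and $G_0=g(\sigma v)$. By (3.3), $\|G-\sigma G_0\|_{1,4}\lesssim\rho^{3/2}+\varepsilon r_2$. With (6.2), (6.6) and $\delta\le\frac1{24}$, we obtain
$$\|\langle t\rangle^{\frac12+\delta}r_2\|_{L^2(0,T)}\lesssim\eta^2+\varepsilon^{1/4}\lesssim\eta^2 .$$
So (6.1) holds with $T=\infty$. The same lemma, used pointwise in time, gives
$$\|v(t)\|_{L^\infty(|x|\le2)}\lesssim\langle t\rangle^{-1/2}.\tag{6.7}$$

By Lemma 5.1(b), (6.1) and Cauchy–Schwarz, the error term in (6.3) contributes $O(\langle t\rangle^{-1/2})$ to $w$. Hence
$$w(t)=\int_0^t\frac{\sin((t-s)\langle D\rangle)}{\langle D\rangle}\big(z^2\Theta+\bar z^2\bar\Theta+2|z|^2\Theta_0\big)(s)\,ds+O_{L^\infty}(\langle t\rangle^{-1/2}).\tag{6.8}$$
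Since $\int_0^t\langle t-s\rangle^{-1/2}\rho(s)\,ds\lesssim\langle t\rangle^{-1/2}\log(2+\varepsilon^2t)$, the decay bound in (a) follows.

For scattering, write $(\partial_t^2+H)v=P(g(v)+J)$, where $\|J\|_{1,4}\lesssim\rho+\varepsilon r_1$ by (3.3). We have $\|v\|_\infty\lesssim\rho^{1/2}\log(2+\varepsilon^2t)$ and $\|g(v)\|_{H^1}\lesssim\varepsilon\|v\|_\infty^{p-1}$. Thus
$$\|g(v)\|_{L^1(t,\infty;H^1)}+\|J\|_{L^2(t,\infty;H^{1,4})}\lesssim\varepsilon(1+\varepsilon^2t)^{-\delta}.$$
The first norm controls the Duhamel tail of $Pg(v)$ in $H^2\times H^1$. For $PJ$, the squared norm of the Duhamel integral over an interval is comparable to
$$\iint\big(H\cos((s-s')\sqrt H)PJ(s),J(s')\big)\,ds\,ds'.$$
By (3.1) and Young's inequality this is $O(\|J\|^2_{L^2H^{1,4}})$ on that interval. This proves (a).

### Step 4: part (b)

Let $\Xi=|B|^{-2}$ and $\Xi_*=|z(0)|^{-2}+\Gamma t\approx1/\rho$. Work on the maximal interval $[0,T_1)$ where $\Xi<2\Xi_*$. Lemma 3.1 gives
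$$\dot\Xi=\Gamma+O(\Xi\kappa),\qquad\frac d{dt}\arg B=\lambda-\frac\mu\Xi+O(\kappa),\qquad\kappa=r_0+\rho^{-1/2}r_0^2+\rho^{\frac{p-1}2}.$$
We have $\rho^{-1/2}r_0^2\lesssim r_0+t^{1/2}r_0^2$. So (6.1) gives $\int_t^\infty\kappa\lesssim\rho(t)^\delta$.

An integration by parts then gives $\int_0^t\kappa/\rho\lesssim\rho(t)^{\delta-1}$. Thus $\Xi=\Xi_*(1+O(\rho^\delta))$, and $T_1=\infty$. Integrating the phase equation and using $z=B(1+O(\rho^{1/2}))$ proves (b).

### Step 5: part (c)

We may assume that $t$ is larger than a fixed constant. Put $c(s)=\Xi_*(s)^{-1-2i\mu/\Gamma}$, so that $|c|\lesssim\langle s\rangle^{-1}$ and $|c'|\lesssim\langle s\rangle^{-2}$. In (6.8) we may replace $z^2$ by $e^{2i\psi_\infty+2i\lambda s}c(s)$ and $|z|^2$ by $|c|$. Indeed, by (b) the difference is $O(\rho^{1+\delta})$, which contributes $O(t^{-1/2})$.

Expand the sine into exponentials, and insert a smooth frequency cutoff near $\pm k_*$. Wherever the frequency of oscillation in $s$ is bounded away from zero, one integration by parts in $s$ and (5.2) give $O(t^{-1/2})$. Therefore
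$$w=2\operatorname{Re}(e^{2i\psi_\infty}\mathcal J)+O(t^{-1/2}),\qquad\mathcal J=\int_0^tc(s)e^{2i\lambda s}e^{i(t-s)\langle D\rangle}\phi\,ds .$$
Here $\hat\phi\in C_c^\infty(\mathbb R\setminus\{0\})$ equals $\hat\Theta/(2i\langle k\rangle)$ near $\pm k_*$. Stationary phase gives, uniformly in $x$,
$$e^{i\tau\langle D\rangle}\phi(x)=\tau^{-1/2}e^{i\sqrt{\tau^2-x^2}}A(x/\tau)+O(\tau^{-3/2}),$$
where $A\in C_c^\infty(\{0<|\xi|<1\})$ and $|A(-k/\langle k\rangle)|=\langle k\rangle^{3/2}|\hat\phi(k)|$. We split $\mathcal J$ into three ranges.

- The range $s\ge t/2$ contributes $O(t^{-1/2})$ by (5.2).
- On $[\sqrt t,t/2]$, the phase $2\lambda s+\sqrt{(t-s)^2-x^2}$ has second derivative of size $1/t$ on an interval containing the support of the amplitude. The amplitude $c(s)(t-s)^{-1/2}A(x/(t-s))$ has supremum and total variation $O(1/t)$. Van der Corput's lemma gives $O(t^{-1/2})$.
- On $[0,\sqrt t]$, linearize the phase and freeze $(t-s)^{-1/2}A$ at $s=0$. The error is $O\big(t^{-1/2}\int_0^{\sqrt t}\langle s\rangle t^{-1}ds\big)=O(t^{-1/2})$.

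Thus, uniformly in $x$,
$$\sqrt t\,\mathcal J=A(x/t)\,e^{i\sqrt{t^2-x^2}}\int_0^{\sqrt t}c(s)e^{i\nu s}ds+O(1),\qquad\nu=2\lambda-\frac t{\sqrt{t^2-x^2}}.\tag{6.9}$$
The main term is understood to be zero when $A(x/t)=0$.

*The case $\mu\ne0$.* The function $c$ has the bounded primitive $\frac i{2\mu}\Xi_*^{-2i\mu/\Gamma}$. On $s\le1/|\nu|$, replacing $e^{i\nu s}$ by $1$ costs $O(1)$. On $s\ge1/|\nu|$, integration by parts gives $O(1)$. So the integral in (6.9) is bounded. Together with (6.7), this gives $\|v\|_\infty\lesssim\langle t\rangle^{-1/2}$.

*The case $\mu=0$.* Now $c>0$, and the integral in (6.9) has modulus at most
$$L(t)=\Gamma^{-1}\log\big(1+\Gamma|z(0)|^2\sqrt t\big).$$
Since $1+L\approx\log(2+\varepsilon^4t)$, the upper bound follows.

For the lower bound, multiply $(H-4\lambda^2)\Psi=\theta$ by $\bar\Psi$, integrate, and take imaginary parts. This gives
$$k_*(|c_+|^2+|c_-|^2)=\lambda\Gamma/2>0.$$
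After a reflection we may assume $c_+\neq0$. Integration by parts gives $\int_0^\infty\sin(k_*x)\Theta\,dx=k_*c_+$. Since $\Theta$ is odd, it follows that $A(k_*/(2\lambda))\ne0$.

For $x=k_*t/(2\lambda)+O(1)$ we have $\nu=O(1/t)$. So the integral in (6.9) equals $L(t)+O(1)$. At such points $\partial_x\sqrt{t^2-x^2}=-k_*+O(1/t)$. We can therefore choose $x$ so that $e^{2i\psi_\infty}A(k_*/(2\lambda))e^{i\sqrt{t^2-x^2}}$ is positive. At that point $\sqrt t\,v\ge c_1L(t)-C$ with $c_1>0$. This completes the proof of Theorem C. ∎

## References

[CDKP] G. Chen, G. Y. Diebou, A. Kairzhan, F. Pusateri, *Global dynamics for the 1D quartic Klein–Gordon equation with an internal mode*, arXiv:2610.06456.

[CGT] J. Colliander, M. Grillakis, N. Tzirakis, *Tensor products and correlation estimates with applications to nonlinear Schrödinger equations*, Comm. Pure Appl. Math. 62 (2009).

[CLY] G. Chen, Y. Li, Z. Yang, *Asymptotic stability of moving kinks with an internal mode*, arXiv:2611.13279.

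[CM] S. Cuccagna, M. Maeda, *The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$*, J. Funct. Anal. 288 (2025).

[CMS] S. Cuccagna, M. Maeda, S. Scrobogna, *Small energy stabilization for 1D nonlinear Klein Gordon equations*, arXiv:2206.08012.

[DM] J.-M. Delort, N. Masmoudi, *Long-time dispersive estimates for perturbations of a kink solution of one-dimensional cubic wave equations*, Mem. Eur. Math. Soc. 1 (2022).

[IT1] M. Ifrim, D. Tataru, *Global solutions for 1D cubic defocusing dispersive equations: Part I*, arXiv:2205.12212.

[IT2] M. Ifrim, D. Tataru, *Global solutions for 1D cubic defocusing dispersive equations, Part IV: general dispersion relations*, arXiv:2410.10052.

[KK1] A. Komech, E. Kopylova, *Weighted energy decay for 1D Klein–Gordon equation*, Comm. Partial Differential Equations 35 (2010).

[KK2] E. Kopylova, A. Komech, *On asymptotic stability of kink for relativistic Ginzburg–Landau equations*, Arch. Ration. Mech. Anal. 202 (2011).

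[KM] M. Kowalczyk, Y. Martel, *Kink dynamics under odd perturbations for (1+1)-scalar field models with one internal mode*, arXiv:2203.04143.

[KMM] M. Kowalczyk, Y. Martel, C. Muñoz, *Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space*, J. Amer. Math. Soc. 30 (2017).

[PV] F. Planchon, L. Vega, *Bilinear virial identities and applications*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[R] *Resonance, energy transfer and radiation damping for cubic Klein–Gordon equations in 2D*, arXiv:2612.10423.

[Se] D. Serre, *Divergence-free positive symmetric tensors and fluid dynamics*, Ann. Inst. H. Poincaré Anal. Non Linéaire 35 (2018).

[SW] A. Soffer, M. I. Weinstein, *Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations*, Invent. Math. 136 (1999).
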